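\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\NN}{\mathcal N}
\newcommand{\CC}{\mathcal C}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bM}{\mathbf M}
\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\begin{document}

\title[Period doubling and simple Toeplitz Hamiltonians]{The dimensional properties of the period doubling and simple Toeplitz Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the spectrum of the period doubling Hamiltonian, which has zero Lebesgue measure, has Hausdorff dimension one for every nonzero coupling. Its density of states measure is exact dimensional of dimension one and has optimal H\"older exponent zero, and all time-averaged transport exponents equal one. We also show that the spectrum has Hausdorff dimension one for every simple Toeplitz potential, and for the weighted Laplacians on the Schreier graphs of the Grigorchuk group.

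For the period doubling model we code the energies by a full shift, on which the density of states measure has maximal entropy. The general case follows from a quadratic identity for the Weyl function.
\end{abstract}

\maketitle

\section{Introduction}

Fix integers $n_k\ge2$ and real numbers $a_k$ taken from a finite set, $k\ge0$. Put $p_0=1$, $p_{k+1}=n_kp_k$ and
\begin{equation}\label{potential}
V(n):=a_k\quad\text{if } p_k\mid n \text{ and } p_{k+1}\nmid n\qquad(n\ge1).
\end{equation}
Let $\Omega$ be the set of two-sided sequences all of whose finite subwords occur in $V$. A \emph{simple Toeplitz Hamiltonian} is an operator
$$
(H_\omega u)_n:=u_{n-1}+u_{n+1}+\omega_nu_n\qquad(\omega\in\Omega)
$$
on $\ell^2(\Z)$. The subshift $\Omega$ is minimal and has a unique invariant probability measure $\mathbb P$. It is aperiodic unless $(a_k)$ is eventually constant. All the $H_\omega$ have the same spectrum $\Sigma$. The \emph{density of states measure} $\NN$ is defined by
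$$
\int_\R g\,d\NN=\int_\Omega\langle\delta_0,g(H_\omega)\delta_0\rangle\,d\mathbb P(\omega).
$$
It has no atoms and its support is $\Sigma$ (see \cite{CL}).

The basic example is the \emph{period doubling Hamiltonian} with coupling $\lambda\neq0$, for which
\begin{equation}\label{pd}
n_k=2,\qquad a_{2k}=0,\qquad a_{2k+1}=\lambda .
\end{equation}
Here $V$ is the fixed point of the substitution $0\to0\lambda$, $\lambda\to00$. With the Fibonacci and Thue--Morse Hamiltonians, it is one of the three standard models of a one-dimensional quasicrystal. We are interested in the dimensions of $\Sigma$ and $\NN$, and we first review what is known.

The Sturm Hamiltonians, which include the Fibonacci one, are the best understood. For frequencies of eventually constant type and coupling larger than $20$, Qu \cite{Q} coded the spectrum by a subshift of finite type. He identified the density of states measure with the measure of maximal entropy, and computed its dimension as entropy divided by a Lyapunov exponent. Damanik, Gorodetski and Yessen \cite{DGY} treated the Fibonacci Hamiltonian at all couplings. For this model the optimal H\"older exponent, the dimension of the density of states measure and the dimension of the spectrum are three distinct numbers in $(0,1)$. See \cite{LW,LQW,CQ} for other frequencies. The dimension of the Thue--Morse spectrum is studied by Liu and Qu \cite{LQ2} and in a recent preprint of Liu and Lv \cite{LL}. None of these potentials is of the form \eqref{potential}.

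For the period doubling Hamiltonian, Bellissard, Bovier and Ghez \cite{BBG} showed in 1991 that $\Sigma$ is a Cantor set of Lebesgue measure zero. Damanik \cite{D} excluded eigenvalues for all $\omega$. Damanik and Tcheremchantsev \cite{DT} obtained a lower bound for the transport exponent of order $p$, which tends to $1/2$ as $p\to\infty$. The dimension of $\Sigma$ has remained undetermined. The best result we know is due to Liu, Qu and Yao \cite{LQY}, who constructed a coding of the spectrum and proved
\begin{equation}\label{known}
\dim_H\Sigma\ge\frac{\ln\frac{1+\sqrt5}2}{\ln4}=0.347\ldots
\end{equation}
They also found a dense subset of $\Sigma$ on which the trace orbit is unbounded.

For all aperiodic simple Toeplitz potentials, Liu and Qu \cite{LQ1} proved that $\Sigma$ has Lebesgue measure zero. Grigorchuk, Lenz and Nagnibeda \cite{GLN} observed that a subshift of this kind governs the weighted Laplacians on the Schreier graphs of the Grigorchuk group. They deduced that the spectrum has measure zero in the anisotropic case. To our knowledge, the dimension was not known in these settings either.

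For a probability measure $\mu$ on $\R$, let $\underline d_\mu(E)$ and $\overline d_\mu(E)$ be the lower and upper limits of $\ln\mu(B(E,r))/\ln r$ as $r\to0$. We call $\mu$ \emph{exact dimensional of dimension $d$} if both equal $d$ for $\mu$-a.e.\ $E$. Its \emph{optimal H\"older exponent} is $\gamma_\mu:=\inf\{\underline d_\mu(E):E\in\supp\mu\}$. Write
$$
\bA(a):=\begin{pmatrix}z-a&-1\\1&0\end{pmatrix}.
$$
Let $K(z,L)$ be the maximum of $\|\bA(v_l)\cdots\bA(v_1)\|$ over all subwords $v_1\cdots v_l$ of $V$ with $l\le L$. Finally, the time-averaged moments of the position operator are
$$
X_\omega(p,T):=\frac2T\int_0^\infty e^{-2t/T}\sum_{n\in\Z}|n|^p\,|\langle\delta_n,e^{-itH_\omega}\delta_0\rangle|^2\,dt .
$$

We prove three theorems.

\begin{thm}\label{main}
Consider the period doubling Hamiltonian with any coupling $\lambda\ne0$.

(i) For $\NN$-a.e.\ $E$ there is a constant $C_E$ such that
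$$
\ln K(E,L)\le C_E(\ln L)^{0.99}\qquad(L\ge2).
$$

(ii) $\NN$ is exact dimensional of dimension one. In particular, $\dim_H\Sigma=1$.

(iii) $\gamma_\NN=0$.

(iv) For every $\omega\in\Omega$ and every $p>0$,
$$
\lim_{T\to\infty}\frac{\ln X_\omega(p,T)}{p\ln T}=1 .
$$
\end{thm}

Let $H^+$ be the Schr\"odinger operator on $\ell^2(\{1,2,\dots\})$ with potential $V$ and Dirichlet boundary condition. Let $\mu$ be its spectral measure for $\delta_1$.

\begin{thm}\label{toeplitz}
For every simple Toeplitz Hamiltonian, $\supp\mu=\Sigma$. For each $\epsilon>0$ and $\mu$-a.e.\ $E$,
\begin{equation}\label{gauge}
\mu(B(E,r))\le r\,\ln\frac1r\,\Big(\ln\ln\frac1r\Big)^{1+\epsilon}\quad\text{for all small } r .
\end{equation}
Consequently $\dim_H(\Sigma\cap U)=1$ for every open set $U$ which meets $\Sigma$.
\end{thm}

The Grigorchuk group $G$ is generated by four involutions $\mathsf a,\mathsf b,\mathsf c,\mathsf d$ of $\{0,1\}^\N$. The map $\mathsf a$ changes the first letter, and
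\begin{gather*}
\mathsf b(0w)=0\mathsf a(w),\qquad \mathsf c(0w)=0\mathsf a(w),\qquad \mathsf d(0w)=0w,\\
\mathsf b(1w)=1\mathsf c(w),\qquad \mathsf c(1w)=1\mathsf d(w),\qquad \mathsf d(1w)=1\mathsf b(w).
\end{gather*}

\begin{thm}\label{group}
Let $\tau,\beta_1,\beta_2,\beta_3$ be real, with $\tau\neq0$ and $\beta_i+\beta_j\ne0$ for $i\ne j$. For every $\xi\in\{0,1\}^\N$, the spectrum of
$$
\Lambda_\xi:=\tau\mathsf a+\beta_1\mathsf b+\beta_2\mathsf c+\beta_3\mathsf d
$$
on $\ell^2(G\xi)$ has Hausdorff dimension one.
\end{thm}

\begin{rem}
(1) Theorem \ref{main} replaces \eqref{known} by the exact value. The three characteristics which are compared in \cite{Q,DGY} are here $0$, $1$ and $1$, whatever the coupling. For the Fibonacci Hamiltonian all three tend to zero as the coupling grows.

(2) Theorem \ref{toeplitz} imposes no condition on the growth of $n_k$. By \cite{LQ1}, the logarithmic factors in \eqref{gauge} cannot be replaced by a constant in the aperiodic case. By \cite{GLN}, the spectrum in Theorem \ref{group} has measure zero unless $\beta_1=\beta_2=\beta_3$. We determine the dimension of $\NN$ only for the period doubling model.

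(3) The plan of the proof of Theorem \ref{main} comes from \cite{Q}. We code the energies so that $\NN$ becomes the measure of maximal entropy, and we study the geometry along a typical symbolic orbit. The outcome is that the Lyapunov exponent of the coding equals its entropy (Remark \ref{young}). The trace map we use is from \cite{BBG}. Our coding is a coarse version of the one in \cite{LQY}, and the growth in Lemma \ref{square} is of the kind behind the unbounded orbits found there.

The uniform estimates which give almost additivity in \cite{Q} are not available here. In their place we attach to each cylinder an effective coupling $\Delta$. A resultant identity shows that $\ln^+\Delta$ has mean $O(\ln k)$ over the cylinders of order $k$. On the other hand, a cylinder on which $\Delta$ is not small makes a definite contribution to this mean at every later order of the same parity. So a typical orbit meets few such cylinders.

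(4) Theorems \ref{toeplitz} and \ref{group} do not use the coding. They rest on the relation between consecutive periodic approximations, which we sum into a quadratic identity for the Weyl function. Renormalization relations for these operators go back to Kunz, Livi and S\"ut\H o \cite{KLS} and to Bartholdi and Grigorchuk \cite{BG}.
\end{rem}

Section \ref{prelim} introduces the periodic approximations and the coding. Section \ref{geo} contains a geometric lemma and two consequences. In Section \ref{dos} we study $\NN$ and count the cylinders on which the effective coupling is not small. Theorem \ref{main} is proved in Section \ref{proofmain}, and Theorems \ref{toeplitz} and \ref{group} in Section \ref{general}.

\section{Preliminaries}\label{prelim}

\subsection{The periodic approximations}

Let $V$ be any potential of the form \eqref{potential}. The words $w_k:=V(1)\cdots V(p_k-1)$ satisfy
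\begin{equation}\label{words}
w_0=\emptyset,\qquad w_{k+1}=(w_ka_k)^{n_k-1}w_k ,
\end{equation}
so they are palindromes. For $k\ge1$ let $H_k$ be the restriction of $H^+$ to $[1,p_k-1]$, and put
\begin{gather*}
D_k(z):=\det(z-H_k),\\
m_k(z):=\langle\delta_1,(H_k-z)^{-1}\delta_1\rangle,\qquad
h_k(z):=\langle\delta_1,(H_k-z)^{-1}\delta_{p_k-1}\rangle .
\end{gather*}
Set $D_0=1$, $m_0=0$ and $h_0=-1$. For real $a$ define
$$
\bM_k(a):=\bA(a)\bA(V(p_k-1))\cdots\bA(V(1)),\qquad t_k(a):=\tr\bM_k(a).
$$
Thus $t_k(a)$ is a monic polynomial in $z$, the discriminant of the periodic potential with period word $w_ka$.

\begin{lem}\label{basic}
(i) We have $h_k=-1/D_k$ and
\begin{equation}\label{matrix}
\bM_k(a)=\begin{pmatrix}(z-a+m_k)D_k&*\\ D_k&m_kD_k\end{pmatrix},\qquad t_k(a)=(z-a+2m_k)D_k .
\end{equation}

(ii) $\bM_{k+1}(a_k)=\bM_k(a_k)^{n_k}$.

(iii) The functions $t_k(a)/D_k$ and $(t_k(a)\pm2)/D_k$ have derivative at least $1$ at every real point where $D_k\ne0$.
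\end{lem}

\begin{proof}
Assertion (ii) follows from \eqref{words}. The others are clear for $k=0$, so let $k\ge1$ and $L=p_k-1$. Since $w_k$ is a palindrome, the restrictions of $z-H_k$ to $[2,L]$ and to $[1,L-1]$ have the same determinant $F$. By Cramer's rule, $m_k=-F/D_k$ and $h_k=-1/D_k$. The transfer matrix over $w_k$ has first row $(D_k,-F)$ and lower left entry $F$. This gives (i).

By the same symmetry,
$$
2(m_k\pm h_k)=\langle\delta_1\pm\delta_L,(H_k-z)^{-1}(\delta_1\pm\delta_L)\rangle .
$$
Hence $m_k$ and $m_k\pm h_k$ have nonnegative derivative between the eigenvalues of $H_k$. Now (iii) follows from (i).
\end{proof}

\subsection{The coding for the period doubling Hamiltonian}\label{coding}

In this subsection and in Sections \ref{geo}--\ref{proofmain} we assume \eqref{pd}. Conjugation by $u_n\mapsto(-1)^nu_n$ turns $H_\omega$ into $-H_{-\omega}$, so we may assume $\lambda>0$. Put
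$$
x_k:=t_k(a_k),\qquad y_k:=t_k(a_{k+1}),\qquad d_k:=x_k-y_k=(-1)^k\lambda D_k .
$$
Lemma \ref{basic} and the identity $\bM^2=(\tr\bM)\bM-I$ give $D_{k+1}=x_kD_k$ and $y_{k+1}=x_k^2-2$. Therefore
\begin{equation}\label{trace}
x_{k+1}=x_ky_k-2,\qquad y_{k+1}=x_k^2-2,\qquad d_{k+1}=-x_kd_k .
\end{equation}
In particular,
\begin{equation}\label{zero}
x_j(E)=0\ \Longrightarrow\ x_{j+1}(E)=-2\ \text{ and }\ x_l(E)=2\quad(l\ge j+2).
\end{equation}
So $|x_k|=2$ at every zero of $D_k=x_0\cdots x_{k-1}$.

The $2^k-1$ zeros of $D_k$ are real and simple. They cut $\R$ into $2^k$ open intervals, which we call the \emph{intervals of order $k$}. Each zero is a pole of $m_k$, since $\delta_1$ is cyclic for $H_k$. Hence $x_k/D_k$ increases from $-\infty$ to $+\infty$ on each interval $I$ of order $k$. It follows that $x_k$ has exactly one zero in $I$ and changes sign there. Since $|x_k|$ tends to $2$ or $\infty$ at the ends of $I$, it also follows that $x_k(I)\supset(-2,2)$.

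We call this zero the \emph{center} of $I$, and write $\CC_k$ for the set of centers of order $k$. The center cuts $I$ into two intervals of order $k+1$. Thus the signs of $x_0,\dots,x_{k-1}$ label the intervals of order $k$ bijectively. Outside the countable set of centers, we code $E$ by
\begin{equation}\label{code}
(\operatorname{sgn}x_k(E))_{k\ge0}\in\{+,-\}^{\N},
\end{equation}
and we denote by $c_k(E)$ the center of the interval of order $k$ which contains $E$. The \emph{effective coupling} of a center $E\in\CC_k$ is
$$
\Delta(E):=|d_k(E)|=|y_k(E)|>0 .
$$

\subsection{Some standard facts}

The \emph{Borel transform} of a finite real measure $\rho$ is $\widehat\rho(z):=\int(E-z)^{-1}d\rho(E)$. We write $\|\rho\|$ for the total variation and $|\cdot|$ for Lebesgue measure. The weak type inequalities for the maximal Poisson and conjugate Poisson integrals (see \cite[Chapters I and III]{G}) give an absolute constant $C$ such that
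\begin{equation}\label{weak}
\Big|\Big\{x\in\R:\sup_{y>0}|\widehat\rho(x+iy)|\ge s\Big\}\Big|\le\frac{C\|\rho\|}s\qquad(s>0).
\end{equation}

The normalized counting measures of the zeros of $D_k$ converge weakly to $\NN$. The Lyapunov exponent $\mathcal L$ of the transfer matrices satisfies $0\le\mathcal L(z)\le L^{-1}\ln K(z,L)$ for all $L\ge1$, and it is given by the Thouless formula $\mathcal L(z)=\int\ln|z-E|\,d\NN(E)$. See \cite{CL} for these facts. Expanding a product of transfer matrices in powers of $z-E$, as in \cite{S}, we get
\begin{equation}\label{perturb}
K(z,L)\le K(E,L)\exp\big(K(E,L)\,L\,|z-E|\big).
\end{equation}

The letters $C$ and $c$ denote positive constants which may change from line to line. They may depend on the operator, but not on the order $k$.

\section{A geometric lemma}\label{geo}

In this section we control the variation of $d_k$ on an interval of order $k$. We then use this to show that the effective coupling of a center forces large effective couplings at certain later centers.

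\begin{lem}\label{distortion}
Let $I$ be an interval of order $k$ with center $E_0$. Then
$$
\left|\frac{d_k(E)}{d_k(E_0)}-1\right|\le\frac{|x_k(E)|}2\qquad(E\in I).
$$
\end{lem}

\begin{proof}
Let $\varepsilon$ be the sign of $D_k$ on $I$, and put $D=\varepsilon D_k$, $x=\varepsilon x_k$. By Lemma \ref{basic} (iii), for $E\ge E_0$ we have $x(E)\ge0$ and
$$
\frac{x(E)+2}{D(E)}\ge\frac2{D(E_0)},\qquad \frac{x(E)-2}{D(E)}\ge\frac{-2}{D(E_0)} .
$$
That is, $1-x(E)/2\le D(E)/D(E_0)\le1+x(E)/2$. For $E\le E_0$ all these inequalities are reversed.
\end{proof}

\begin{lem}\label{square}
Let $I$ be an interval of order $k$ whose center $E_0$ satisfies $\Delta(E_0)\ge100$. Then $I$ contains two points $E\in\CC_{k+2}$ such that
$$
\Delta(E)\ge\frac{\Delta(E_0)^2}{100}\qquad\text{and}\qquad|E-E_0|\le\frac{16\lambda}{\Delta(E_0)} .
$$
\end{lem}

\begin{proof}
Write $\Delta=\Delta(E_0)$. There are two disjoint closed intervals in $I$ on which $1\le|x_k|\le\sqrt3$, with $|x_k|=1$ at one endpoint and $|x_k|=\sqrt3$ at the other. Let $J$ be one of them. On $J$ we have $|y_{k+1}|\le1$, and $|d_k|\ge\Delta/8$ by Lemma \ref{distortion}. Hence
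$$
|x_{k+1}|\ge|x_kd_k|-|y_{k+1}|\ge\Delta/8-1>2\quad\text{on } J .
$$
At the endpoints of $J$, $y_{k+1}$ takes the values $-1$ and $1$. So $x_{k+2}=x_{k+1}y_{k+1}-2$ vanishes at some $E\in J$. At this point
$$
\Delta(E)=|x_{k+1}^2-2|\ge(\Delta/8-1)^2-2\ge\Delta^2/100 .
$$
Finally, Lemma \ref{basic} (iii) gives $|E-E_0|\le|x_k(E)/D_k(E)|\le16\lambda/\Delta$.
\end{proof}

\begin{lem}\label{boost}
For each $0<\delta\le1$ there is an integer $n\ge4$, with $2^n\le C\delta^{-4}$, which has the following property. If an interval $I$ of order $j$ has center $E_0$ and $\Delta(E_0)\ge\delta$, then $I$ contains a point $E\in\CC_{j+n}$ with $\Delta(E)\ge100e$.
\end{lem}

\begin{proof}
Let $n$ be the least even integer with $2^{(n-2)/2}\delta^2/32\ge17$. The point $E_0$ is the common endpoint of two intervals of order $j+n$, both contained in $I$. Since $d_{j+1}=-x_jd_j$ changes sign at $E_0$, it is negative on one of them. Let $E$ be the center of that one. From now on all polynomials are evaluated at $E$. By \eqref{zero} and continuity,
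$$
x_{j+1}<0,\qquad x_{j+2},\dots,x_{j+n-1}>0,\qquad x_{j+n}=0 .
$$
Since $x_ly_l=x_{l+1}+2$, we get $y_{j+1}<0$ and $y_{j+2},\dots,y_{j+n-1}>0$. Equivalently,
\begin{equation}\label{root2}
|x_j|<\sqrt2,\qquad|x_l|>\sqrt2\quad(j+1\le l\le j+n-2).
\end{equation}

We claim that $|x_j|>\delta/8$. Otherwise Lemma \ref{distortion} gives $|d_j|\ge\delta/2\ge4|x_j|$, so that
$$
x_{j+1}=x_j^2-2-|x_jd_j|\le-2-3x_j^2 .
$$
Then $y_{j+2}\ge2$ and $x_{j+2}\ge(2+3x_j^2)(2-x_j^2)-2\ge2$. By \eqref{trace}, $x_l,y_l\ge2$ for all $l\ge j+2$. This contradicts $x_{j+n}=0$ and proves the claim.

By \eqref{root2} and Lemma \ref{distortion}, $|d_j|\ge\delta/4$. Hence $|d_{j+1}|\ge\delta^2/32$, and then $|d_{j+n-1}|\ge17$ by \eqref{root2} and the choice of $n$. We have $d_{j+2}<0$, and the signs of $d_{j+2},\dots,d_{j+n-1}$ alternate. As $n$ is even, $d_{j+n-1}>0$. Thus $x_{j+n-1}=y_{j+n-1}+d_{j+n-1}\ge17$, and $\Delta(E)=x_{j+n-1}^2-2\ge287>100e$.
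\end{proof}

\section{The density of states measure}\label{dos}

\subsection{$\NN$ and the measure of maximal entropy}

Define
$$
\psi(E):=\pi\,\NN((E,\infty)).
$$
Since $\NN$ has no atoms, $\psi$ is uniformly distributed on $[0,\pi]$ under $\NN$.

\begin{lem}\label{entropy}
Every interval of order $k$ has $\NN$-measure $2^{-k}$. Thus the coding \eqref{code} sends $\NN$ to the measure of maximal entropy of the full shift. Moreover, $2^k\psi$ maps $\CC_k$ bijectively onto $\{(i+\frac12)\pi:0\le i<2^k\}$, and $D_k$ has the sign of $\sin2^k\psi$ wherever the latter is nonzero.
\end{lem}

\begin{proof}
For $l\ge k$, an interval of order $k$ contains $2^{l-k}-1$ of the $2^l-1$ zeros of $D_l$. Letting $l\to\infty$ gives the first assertion. Now number the intervals of order $k$ from the right, starting with $0$. On the $i$-th one, $i\pi\le2^k\psi\le(i+1)\pi$ and $D_k$ has sign $(-1)^i$. At its endpoints $2^k\psi\in\pi\Z$, and its center divides its mass equally.
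\end{proof}

\subsection{A recursion over the doubling map}

Wherever $\sin2^k\psi(E)\neq0$, put
\begin{equation}\label{defZ}
Z_k(E):=\frac{2\sin2^k\psi(E)}{D_k(E)}=\frac{2\lambda\,|\sin2^k\psi(E)|}{|d_k(E)|}>0 .
\end{equation}
If $Z_k(E)$ is defined, so is $Z_j(E)$ for all $j\le k$. Note that $Z_0\le2$.

\begin{lem}\label{walk}
(i) If $Z_k(E)$ is defined, there is $\alpha_k=\alpha_k(E)\in[0,\lambda]$ such that $t_k(\alpha_k)=2\cos2^k\psi$ at $E$. In particular $|x_k|\le2+|d_k|$ at $E$.

(ii) If $Z_{k+1}(E)$ is defined, then $|Z_{k+1}-Z_k|\le\lambda\,|\tan2^k\psi|$ at $E$.
\end{lem}

\begin{proof}
(i) Let $\psi_a$ be the analogue of $\psi$ for the periodic potential with period word $w_ka$. The potential $V$ lies between the periodic potentials with $a=0$ and $a=\lambda$. By the min-max principle, $\psi_0(E)\le\psi(E)\le\psi_\lambda(E)$. Since $\psi_a(E)$ is continuous in $a$, it equals $\psi(E)$ for some $a=\alpha_k\in[0,\lambda]$. As $2^k\psi_a(E)\notin\pi\Z$, Floquet theory (see \cite[Chapter 7]{T}) shows that $E$ lies inside a band and that $t_k(a)=2\cos2^k\psi_a(E)$. Finally $|x_k-t_k(\alpha_k)|\le\lambda|D_k|$ by \eqref{matrix}.

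(ii) Write $\theta=2^k\psi$ and $r=Z_{k+1}/Z_k=2\cos\theta/x_k$. By \eqref{matrix} and \eqref{trace},
$$
4\cos^2\theta-2=t_{k+1}(\alpha_{k+1})=x_k^2-2+(a_k-\alpha_{k+1})x_kD_k .
$$
Therefore $r^2-1=(a_k-\alpha_{k+1})D_k/x_k$. Since $D_k/x_k=r\tan\theta/Z_k$, this reads
$$
Z_{k+1}^2-Z_k^2=(a_k-\alpha_{k+1})\,Z_{k+1}\tan\theta .
$$
Dividing by $Z_{k+1}+Z_k$ gives the result.
\end{proof}

\begin{prop}\label{mean}
For all $k\ge0$,
$$
2^{-k}\sum_{E\in\CC_k}\ln^+\Delta(E)\le C\ln(k+2).
$$
\end{prop}

\begin{proof}
On $\CC_k$ we have $Z_k=2/|D_k|=2\lambda/\Delta$. The polynomials $x_k$ and $D_k$ are monic. Computing their resultant in two ways, we get
$$
\prod_{x_k(E)=0}|D_k(E)|=\prod_{D_k(E)=0}|x_k(E)|=2^{2^k-1}.
$$
Hence $\prod_{\CC_k}Z_k=2$, and so $\sum_{\CC_k}\ln^+(1/Z_k)\le\sum_{\CC_k}\ln^+Z_k$. It is therefore enough to bound the average of $\ln^+Z_k$ over $\CC_k$.

By Lemma \ref{walk} (ii),
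$$
Z_k^{1/2}\le\sqrt2+\sqrt\lambda\sum_{j<k}|\tan2^j\psi|^{1/2}.
$$
Fix $j<k$ and put $q=2^{k-j}$. By Lemma \ref{entropy}, the distance from $2^j\psi$ to $\frac\pi2+\pi\Z$ takes on $\CC_k$ the values $(l+\frac12)\pi/q$, $0\le l<q/2$, each equally often. So the average of $|\tan2^j\psi|^{1/2}$ is bounded by an absolute constant, and the average of $Z_k^{1/2}$ is at most $C(k+1)$. We conclude by Jensen's inequality, using $\ln^+Z\le2\ln(1+Z^{1/2})$.
\end{proof}

\subsection{The effective coupling along a typical orbit}

\begin{prop}\label{count}
Let $k\ge2$, $\eta>0$ and $1/k\le\delta\le1$. Then
\begin{align}
\sum_{j=0}^k\NN\{E:\Delta(c_j(E))\ge100e^\eta\}&\le\frac{C\ln k}\eta,\label{large}\\
\sum_{j=0}^k\NN\{E:\Delta(c_j(E))\ge\delta\}&\le\frac{C\ln k}{\delta^4}.\label{small}
\end{align}
\end{prop}

\begin{proof}
Put $\ell(E):=\ln(\Delta(E)/100)$ and $A_j(\eta):=\#\{E\in\CC_j:\ell(E)\ge\eta\}$. By Lemma \ref{entropy}, the $j$-th term in \eqref{large} is $2^{-j}A_j(\eta)$. Intervals of the same order are disjoint, so Lemma \ref{square} gives $A_{j+2}(2\eta)\ge2A_j(\eta)$. Iterating, we obtain
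$$
2^{-(k-2i)}A_{k-2i}(\eta)\le2^{-k}\,2^iA_k(2^i\eta)\qquad(0\le2i\le k).
$$
For each $E\in\CC_k$, the sum of $2^i$ over all $i\ge0$ with $2^i\eta\le\ell(E)$ is at most $2\ln^+\Delta(E)/\eta$. Hence, by Proposition \ref{mean},
$$
\sum_{0\le2i\le k}2^{-(k-2i)}A_{k-2i}(\eta)\le\frac2\eta\,2^{-k}\sum_{E\in\CC_k}\ln^+\Delta(E)\le\frac{C\ln k}\eta .
$$
The same argument with $k-1$ in place of $k$ handles the remaining $j$. This proves \eqref{large}.

By Lemma \ref{boost}, the $j$-th term in \eqref{small} is at most $2^{-j}A_{j+n}(1)$, where $2^n\le C\delta^{-4}\le Ck^4$. So \eqref{small} follows from \eqref{large}, applied with $k+n$ and $\eta=1$.
\end{proof}

Write $s_j:=|\sin2^j\psi(E)|$.

\begin{prop}\label{typical}
For $\NN$-a.e.\ $E$, and for all large $k$ which are powers of two,
$$
\sum_{j=0}^k\ln\Big(1+\frac{2|d_j(E)|}{s_j^2}\Big)\le k^{0.99}\qquad\text{and}\qquad Z_k(E)\le Ck^3 .
$$
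\end{prop}

\begin{proof}
Write $\Delta_j=\Delta(c_j(E))$ and consider the following conditions:
\begin{itemize}
\item[(a)] $\Delta_j\le100\exp((\ln k)^3)$ for all $j\le k$;
\item[(b)] $\Delta_j\le k^{-1/8}$ for all but at most $k^{3/4}$ indices $j\le k$;
\item[(c)] $s_j\ge k^{-2}$ for all $j\le k$;
\item[(d)] $s_j\ge k^{-1/32}$ for all but at most $k^{63/64}$ indices $j\le k$.
\end{itemize}
We use Proposition \ref{count}, the bound $\NN\{s_j<s\}\le s$ and Markov's inequality. They show that these conditions fail on sets of measure at most $C(\ln k)^{-2}$, $Ck^{-1/4}\ln k$, $Ck^{-1}$ and $Ck^{-1/64}$, respectively. These bounds are summable over $k=2^i$. So for a.e.\ $E$, all four conditions hold for all large $k=2^i$.

Next we pass from $\Delta_j$ to $d_j=d_j(E)$. By Lemma \ref{distortion},
\begin{equation}\label{pass}
|d_j|\le\Delta_j(1+|x_j|/2).
\end{equation}
Since $|x_j|\le2+|d_j|$, this gives
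\begin{equation}\label{good}
|d_j|\le4\Delta_j\quad\text{if }\Delta_j\le1 .
\end{equation}
Suppose that $|x_{j-1}|>2$ and $|x_j|>2$. Then $y_j>2$, so $|x_{j+1}|>2$ and $x_{j+1}$ has the sign of $x_j$. By induction the code \eqref{code} is eventually constant. By Lemma \ref{entropy} this happens only on a null set. So for a.e.\ $E$ and every $j\ge1$, either $|x_j|\le2$ or $|x_{j-1}|\le2$. Using \eqref{pass} and $|d_j|=|x_{j-1}d_{j-1}|$, we get
\begin{equation}\label{bad}
|d_j|\le4\max(\Delta_{j-1},\Delta_j)\quad(j\ge1),\qquad|d_0|=\lambda .
\end{equation}

By (b), (d) and \eqref{good}, all but $2k^{63/64}$ terms of the sum are at most $8k^{-1/16}$. By (a), (c) and \eqref{bad}, every term is at most $C(\ln k)^3$. As $63/64<0.99$, the first estimate follows. The second follows from (c) and Lemma \ref{walk} (ii), because $|\tan2^j\psi|\le2/s_{j+1}$.
\end{proof}

\section{Dimension, optimal H\"older exponent and transport}\label{proofmain}

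\subsection{Proof of Theorem \ref{main} (i)}

Fix $E$ as in Proposition \ref{typical} and evaluate all matrices at $z=E$. Put
$$
\bS(b):=\begin{pmatrix}1&-b\\0&1\end{pmatrix},\qquad
\bC_j:=\begin{pmatrix}1&0\\0&Z_j/2\end{pmatrix}\bS\Big(\frac{E-\alpha_j}2\Big).
$$
By \eqref{matrix}, both diagonal entries of $\bC_j\bM_j(\alpha_j)\bC_j^{-1}$ equal $t_j(\alpha_j)/2=\cos2^j\psi$. Its lower left entry is $Z_jD_j/2=\sin2^j\psi\ne0$, and its determinant is one. So it is a rotation.

We have $\bM_j(a_j)=\bS(a_j-\alpha_j)\bM_j(\alpha_j)$ and $\bC_j\bS(b)\bC_j^{-1}=\bS(2b/Z_j)$. Therefore, by \eqref{defZ},
\begin{equation}\label{step1}
\|\bC_j\bM_j(a_j)\bC_j^{-1}\|\le1+\frac{2\lambda}{Z_j}=1+\frac{|d_j|}{s_j}.
\end{equation}
Moreover,
$$
\bC_j\bC_{j+1}^{-1}=\begin{pmatrix}1&(\alpha_j-\alpha_{j+1})/Z_{j+1}\\0&Z_j/Z_{j+1}\end{pmatrix}.
$$
So Lemma \ref{walk} (ii) gives
\begin{equation}\label{step2}
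\|\bC_j\bC_{j+1}^{-1}\|\le1+\frac{\lambda(1+|\tan2^j\psi|)}{Z_{j+1}}\le1+\frac{2|d_{j+1}|}{s_{j+1}^2}.
\end{equation}

Let $0\le n<2^k$ and $\bT(n):=\bA(V(n))\cdots\bA(V(1))$. Cut $[1,n]$ into blocks according to the binary expansion of $n$, the longest block first. This gives $\bT(n)=\bB_0\bB_1\cdots\bB_{k-1}$, where each $\bB_j$ is $\bM_j(a_j)$ or the identity. Thus
$$
\bT(n)=\bC_0^{-1}\Big[\prod_{j=0}^{k-1}(\bC_j\bB_j\bC_j^{-1})(\bC_j\bC_{j+1}^{-1})\Big]\bC_k ,
$$
with the factors ordered from left to right. By \eqref{step1}, \eqref{step2} and Proposition \ref{typical}, $\ln\|\bT(n)\|\le3k^{0.99}$ whenever $k$ is a large power of two.

A subword of $V$ of length at most $2^{k-2}$ occurs in $w_{k-2}\,0\,w_{k-2}$ or in $w_{k-2}\,\lambda\,w_{k-2}$, hence in $w_k$. Its transfer matrix is thus $\bT(n)\bT(n')^{-1}$ with $n,n'<2^k$. It follows that $\ln K(E,2^{k-2})\le6k^{0.99}$ for all large $k=2^i$. Since $K(E,L)$ is nondecreasing in $L$, (i) follows.
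\qed

\subsection{Proof of Theorem \ref{main} (ii)}

Let $0<r<1$, $L=\lceil1/r\rceil$ and $K=K(E,L)$. By the Thouless formula and \eqref{perturb},
$$
\frac{\ln2}2\,\NN(B(E,r))\le\mathcal L(E+ir)-\mathcal L(E)\le\frac{\ln K}L+Kr\le2Kr .
$$
Hence
\begin{equation}\label{ball}
\NN(B(E,r))\le6r\,K(E,\lceil1/r\rceil).
\end{equation}
By (i), $\underline d_\NN(E)\ge1$ for $\NN$-a.e.\ $E$. The upper local dimension of any probability measure on $\R$ is at most one almost everywhere. So $\NN$ is exact dimensional of dimension one, and $\dim_H\Sigma=1$ by the mass distribution principle (see \cite[Chapter 10]{F}).
\qed

\begin{rem}\label{young}
Let $I_k(E)$ be the interval of order $k$ which contains $E$. Lemma \ref{entropy} and (ii) give $|I_k(E)|\ge2^{-k-o(k)}$ for a.e.\ $E$. The bounded intervals of order $k$ have total length at most $\lambda+4$, so by the Borel--Cantelli lemma $|I_k(E)|\le k^22^{-k}$ for a.e.\ $E$ and large $k$. Hence $-k^{-1}\ln|I_k(E)|\to\ln2$. The formula ``dimension equals entropy over Lyapunov exponent'' of \cite{Q} thus holds here in the form $1=\ln2/\ln2$.
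\end{rem}

\subsection{Proof of Theorem \ref{main} (iii)}

By Lemma \ref{boost} there is a center $E_0$, of some order $j$, with $\Delta(E_0)\ge100e$. Lemma \ref{square} then gives centers $E_n\in\CC_{j+2n}$ with
$$
\Delta(E_n)\ge100\exp(2^n),\qquad|E_{n+1}-E_n|\le\lambda\exp(-2^n).
$$
They converge to a point $E_\infty$, and $|E_n-E_\infty|<r_n:=2\lambda\exp(-2^n)$. The points $E_n$ and $E_{n+1}$ are distinct zeros of $D_{j+2n+3}$, so an interval of order $j+2n+3$ lies between them. Hence $\NN(B(E_\infty,r_n))\ge2^{-j-2n-3}$. Thus $E_\infty\in\Sigma$ and $\underline d_\NN(E_\infty)=0$.
\qed

\subsection{Proof of Theorem \ref{main} (iv)}

The ballistic bound $X_\omega(p,T)\le C_pT^p$, $T\ge1$, holds for every bounded potential. For the lower bound we follow the method of \cite{DT}.

Fix $0<\epsilon<1$. By (i) there are a constant $C_0$ and a set $\mathcal G\subset\Sigma$ with $\NN(\mathcal G)>0$ such that $K(E,L)\le C_0L^\epsilon$ for all $E\in\mathcal G$ and $L\ge1$. Let $T$ be large and let $U$ be the $1/T$-neighborhood of $\mathcal G$. By \eqref{ball}, a maximal $1/T$-separated subset of $\mathcal G$ has at least $cT^{1-\epsilon}$ points. Hence $|U|\ge cT^{-\epsilon}$.

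Let $L=\lfloor T^{1-\epsilon}\rfloor$, $x\in U$ and $z=x+i/T$. By \eqref{perturb}, $K(z,L)\le CT^\epsilon$. The vector $u=(H_\omega-z)^{-1}\delta_0$ satisfies $u_{-1}+u_1+(\omega_0-z)u_0=1$. So one of $(u_1,u_0)$ and $(u_0,u_{-1})$ has norm at least $c$. Away from the origin $u$ solves the eigenvalue equation, and a transfer matrix has the same norm as its inverse. Therefore
$$
\sum_{|n|\ge L/2}|u_n|^2\ge cLT^{-2\epsilon}.
$$
By Parseval's formula,
$$
X_\omega(p,T)=\frac1{\pi T}\int_\R\sum_n|n|^p\,|\langle\delta_n,(H_\omega-x-i/T)^{-1}\delta_0\rangle|^2dx\ge c\,T^{p-(p+4)\epsilon},
$$
where $c$ depends on $p$ and $\epsilon$. As $\epsilon$ is arbitrary, (iv) follows.
\qed

\section{Simple Toeplitz potentials and the Grigorchuk group}\label{general}

In this section we no longer assume \eqref{pd}.

\subsection{A criterion for dimension one}

By a Jacobi matrix we mean a real symmetric tridiagonal matrix with nonzero off-diagonal entries.

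\begin{prop}\label{criterion}
Let $J$ be a bounded Jacobi matrix on $\ell^2(\{1,2,\dots\})$, and let $\mu$ be its spectral measure for $\delta_1$. For $k\ge2$ let $J_k$ be a Jacobi matrix of size $L_k\ge2^k-1$. Assume that $\sup_k\|J_k\|<\infty$, and that $J_k$ agrees with the upper left block of $J$, except possibly in the last diagonal entry. Put
$$
m_k(z)=\langle\delta_1,(J_k-z)^{-1}\delta_1\rangle,\qquad h_k(z)=\langle\delta_1,(J_k-z)^{-1}\delta_{L_k}\rangle .
$$
Suppose that
\begin{equation}\label{hyp}
m_k^2-h_k^2=\widehat\rho_k\quad\text{for a real measure $\rho_k$ with }\|\rho_k\|\le Ck .
\end{equation}
Then \eqref{gauge} holds for each $\epsilon>0$ and $\mu$-a.e.\ $E$. Moreover $\supp\mu=\sigma_{\rm ess}(J)$, and every Borel set of positive $\mu$-measure has Hausdorff dimension one.
\end{prop}

\begin{proof}
Let $[-R,R]$ contain the spectra of $J$ and of all $J_k$. Let $\im z\ge2^{-k/2}$. The function $E\mapsto(E-z)^{-1}$ has Lipschitz constant at most $2^k$. By Jackson's theorem it is approximated on $[-R,R]$, with error at most $C2^k/(L_k-2)\le4C$, by a polynomial $P$ of degree at most $L_k-2$. For such a polynomial,
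$$
\langle\delta_1,P(J_k)\delta_1\rangle=\langle\delta_1,P(J)\delta_1\rangle,\qquad\langle\delta_1,P(J_k)\delta_{L_k}\rangle=0 .
$$
So $|\widehat\mu(z)-m_k(z)|$ and $|h_k(z)|$ are bounded independently of $k$ and $z$. By \eqref{hyp}, there is a constant $C_1$ such that
\begin{equation}\label{quadratic}
|\widehat\mu(z)|^2\le C_1+2|\widehat\rho_k(z)|\qquad(\im z\ge2^{-k/2}).
\end{equation}

Let $s\ge\sqrt{50C_1}$ and define
$$
F(k,s):=\{E:\mu(B(E,r))>sr\text{ for some }r\ge2^{-k/2}\}.
$$
For $E\in F(k,s)$, the radii $r$ with this property are less than $1/s$. Choose one of them, $r_E$, which exceeds half of their supremum. Then $\mu(B(E,5r_E))\le5sr_E$. The Vitali covering lemma selects disjoint balls $B_i$ among the $B(E,r_E)$, of radii $r_i$, such that $\mu(F(k,s))\le5s\sum_ir_i$. For $x\in B_i$,
$$
\im\widehat\mu(x+\sqrt{-1}\,r_i)\ge\frac{\mu(B_i)}{5r_i}>\frac s5 .
$$
By \eqref{quadratic}, $|\widehat\rho_k|\ge s^2/100$ at the same point. Now \eqref{weak} gives $\sum_ir_i\le Ck/s^2$, and so
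$$
\mu(F(k,s))\le Ck/s .
$$

Take $k=2^n$ and $s=2^nn^{1+\epsilon/2}$. By the Borel--Cantelli lemma, $\mu$-a.e.\ $E$ lies in only finitely many of the corresponding sets $F(k,s)$. Given a small $r$, choose $k=2^n$ with $2^{-k/2}\le r<2^{-k/4}$. Then $\mu(B(E,r))\le2^nn^{1+\epsilon/2}r$ and $2^n<4\log_2(1/r)$. This implies \eqref{gauge}.

The statement on dimension follows from the mass distribution principle. Also $\mu$ has no atoms. Since $\delta_1$ is cyclic, $\sigma(J)=\supp\mu$, and this set has no isolated points. So it equals $\sigma_{\rm ess}(J)$.
\end{proof}

\subsection{Proof of Theorem \ref{toeplitz}}

We apply Proposition \ref{criterion} with $J=H^+$ and $J_k=H_k$. Put $Q_k:=m_k^2-h_k^2$, and let $z$ be nonreal. By Lemma \ref{basic} (i),
\begin{equation}\label{disc}
\frac{t_k(a)^2-4}{D_k^2}=(z-a)^2+4(z-a)m_k+4Q_k .
\end{equation}
For $\bM\in SL(2,\mathbb C)$, the traceless part of $\bM^n$ is a scalar multiple of that of $\bM$. The traceless part of $\bM$ has determinant $1-(\tr\bM)^2/4$, and the same lower left entry as $\bM$. By Lemma \ref{basic} (i) and (ii), we conclude that
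$$
\frac{t_{k+1}(a_k)^2-4}{D_{k+1}^2}=\frac{t_k(a_k)^2-4}{D_k^2}.
$$
In view of \eqref{disc}, this means $Q_{k+1}-Q_k=(a_k-z)(m_{k+1}-m_k)$. Since $m_0=0$ and $Q_0=-1$, summation gives the quadratic identity
\begin{equation}\label{loop}
m_k^2-h_k^2=-1-zm_k+\sum_{j<k}a_j(m_{j+1}-m_j).
\end{equation}

For $j\ge1$, let $\nu_j$ be the spectral measure of $H_j$ for $\delta_1$, and let $\nu_0=0$. Then $m_j=\widehat\nu_j$. For $k\ge1$, the right side of \eqref{loop} is the Borel transform of
$$
d\rho_k(E)=-E\,d\nu_k(E)+\sum_{j<k}a_j\,d(\nu_{j+1}-\nu_j)(E).
$$
We have $\|\rho_k\|\le2+(2k+1)\max_j|a_j|$, so \eqref{hyp} holds.

It remains to identify $\sigma_{\rm ess}(H^+)$. By \cite{LS}, it is the union of the spectra of the two-sided operators which arise as limits of translates of $H^+$. These are operators $H_\omega$ with $\omega\in\Omega$, so $\sigma_{\rm ess}(H^+)=\Sigma$. Thus $\supp\mu=\Sigma$, and every open set which meets $\Sigma$ has positive $\mu$-measure.
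\qed

\subsection{Proof of Theorem \ref{group}}

Let $J_k$ be the operator $\tau\mathsf a+\beta_1\mathsf b+\beta_2\mathsf c+\beta_3\mathsf d$ on $\ell^2(\{0,1\}^k)$, $k\ge1$. Each of $\mathsf b,\mathsf c,\mathsf d$ can change only the letter which follows the first $0$ of a word. When there is such a letter, exactly two of them change it. So the last letter of a word of length $k+1$ can be changed only if the word begins with $w=1^{k-1}0$. Splitting the words according to their last letter, we get
\begin{equation}\label{glue}
J_{k+1}=J_k\oplus J_k-\kappa_k\langle v,\cdot\rangle v,\qquad v=\delta_{w1}-\delta_{w0}.
\end{equation}
Here $\kappa_k$ is one of the three nonzero numbers $\beta_i+\beta_j$. The matrix $J_1$ has diagonal entries $\beta:=\beta_1+\beta_2+\beta_3$ and off-diagonal entries $\tau$.

Order the words of length one as $1,0$. Order the words of length $k+1$ by listing first the words $u1$ in the order of $u$, and then the words $u0$ in the reverse order. The list of length $k$ then runs from $1^k$ to $1^{k-1}0$. By induction, $J_k$ is a Jacobi matrix of size $2^k$, invariant under reversal of the order. It agrees with the upper left block of $J_{k+1}$, except in the last diagonal entry. So the $J_k$ converge entrywise to a bounded Jacobi matrix $J$, as in Proposition \ref{criterion}.

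By the symmetry of $J_k$, $\langle v,(J_k\oplus J_k-z)^{-1}v\rangle=2m_k$. The formula for the resolvent of the rank one perturbation \eqref{glue} gives
$$
m_{k+1}=m_k+f_k,\qquad h_{k+1}=-f_k,\qquad f_k:=\frac{\kappa_kh_k^2}{1-2\kappa_km_k}.
$$
Hence $Q_k:=m_k^2-h_k^2$ satisfies
$$
Q_{k+1}-Q_k=2m_kf_k+h_k^2=\frac{f_k}{\kappa_k}=\frac{m_{k+1}-m_k}{\kappa_k}.
$$
Also $Q_1=((\beta-z)^2-\tau^2)^{-1}$ is the Borel transform of a measure of total variation $1/|\tau|$. Each $m_k$ is the Borel transform of a probability measure, so \eqref{hyp} holds. By Proposition \ref{criterion}, $\dim_H\sigma_{\rm ess}(J)=1$.

Finally we show that $\sigma_{\rm ess}(J)\subset\sigma(\Lambda_\xi)$. Consider the map $u\mapsto u\,\xi_{k+1}\xi_{k+2}\cdots$ on $\{0,1\}^k$. It commutes with $\mathsf a$. It also commutes with $\mathsf b,\mathsf c,\mathsf d$, except possibly at the two end words $1^k$ and $1^{k-1}0$, which these generators fix. So its image lies in $G\xi$, and it intertwines $J_k$ and $\Lambda_\xi$ on functions which vanish at the end words. If $E\in\sigma_{\rm ess}(J)$, there are finitely supported unit vectors $\varphi$ with $\varphi_1=0$ and $\|(J-E)\varphi\|$ arbitrarily small. For large $k$, the map above carries such a vector to $\ell^2(G\xi)$ without changing this norm. Hence $E\in\sigma(\Lambda_\xi)$.
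\qed

\end{document}
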